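\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\k{\Bbbk}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\n{\mathfrak n}
\def\wt{\operatorname{wt}}\def\ch{\operatorname{ch}}\def\Hom{\operatorname{Hom}}
\def\la{\langle}\def\ra{\rangle}
\newtheorem{THM}{Theorem}\newtheorem{COR}{Corollary}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}\newtheorem{Prop}[Th]{Proposition}\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}\newtheorem{Def}[Th]{Definition}

\begin{document}
\title{Cyclotomic categorification without symmetrizability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an arbitrary generalized Cartan matrix. We prove that its cyclotomic quiver Hecke algebras categorify the irreducible integrable highest weight modules of the Kac-Moody algebra $\g(A)$. For symmetrizable $A$ this is the conjecture of Khovanov and Lauda, proved by Kang-Kashiwara and Webster. In general there is no grading, quantum group or Casimir operator. We replace them by a determinant computation and an estimate on the leading terms of singular vectors. As a consequence, the negative part of the enveloping algebra of every Kac-Moody algebra has an integral basis with nonnegative structure constants which is compatible with all these modules.
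\end{abstract}
\maketitle

\noindent{\it Key words:} quiver Hecke algebra, categorification, non-symmetrizable Kac-Moody algebra, perfect basis, string parametrization.

\noindent{\it Subject Classification:} 17B67, 20C08, 18N25.

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $A=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix and $\g=\g(A)$ its Kac-Moody algebra. Khovanov and Lauda \cite{KL1,KL2} and Rouquier \cite{R} introduced the quiver Hecke algebras $R(\beta)$, indexed by the positive root cone. Each dominant integral weight $\lambda$ gives cyclotomic quotients $R^\lambda(\beta)$, related by restriction functors $E_i$ and induction functors $F_i$ (Section \ref{sec-KLR}). The cyclotomic categorification problem asks whether their projective modules categorify the irreducible module $L(\lambda)$.

For symmetrizable $A$ this was conjectured by Khovanov and Lauda. It was proved in type $A$ by Brundan and Kleshchev \cite{BrK}, for crystals and ranks of Grothendieck groups by Lauda and Vazirani \cite{LV}, and in full by Kang and Kashiwara \cite{KK} and Webster \cite{W1}. It was extended to symmetrizable Borcherds-Cartan matrices in \cite{KKO}. Rouquier's algebras are defined for every $A$, but as far as we know the non-symmetrizable case has remained open. Our main result settles it.

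\begin{THM}\label{THM-main}
Let $A$ be any generalized Cartan matrix and $\lambda$ a dominant integral weight.
\begin{enumerate}
\item The algebras $R^\lambda(\beta)$ are finite dimensional. The functors $E_i,F_i$ are exact and preserve projectives. On $R^\lambda(\beta)$-modules, with $\ell=\la h_i,\lambda-\beta\ra$, there are natural isomorphisms
$$E_jF_i\cong F_iE_j\ \ (i\ne j),\qquad E_iF_i\cong F_iE_i\oplus 1^{\oplus\ell}\ \ (\ell\ge0),\qquad F_iE_i\cong E_iF_i\oplus 1^{\oplus(-\ell)}\ \ (\ell\le0).$$
\item There is an isomorphism
$$\bigoplus_\beta K_0(R^\lambda(\beta)\textup{-proj})\cong L(\lambda)_\Z$$
which takes $[E_i],[F_i]$ to $e_i,f_i$ and the form $\dim\Hom$ to the contravariant form.
\end{enumerate}
\end{THM}

\begin{COR}\label{COR-dim}
The algebra $R^\lambda(\beta)$ has exactly $\dim L(\lambda)_{\lambda-\beta}$ simple modules, and its Cartan matrix is positive definite. For words $\nu,\nu'$ of weight $\beta$ we have $\dim e(\nu)R^\lambda(\beta)e(\nu')=(f_\nu v_\lambda,f_{\nu'}v_\lambda)$.
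\end{COR}

The construction of canonical bases through quantum groups also needs a symmetrization. The simple modules supply a substitute in all types. It may depend on the field and the parameters used to define $R(\beta)$.

\begin{THM}\label{THM-basis}
For every $A$, the ring $U_\Z^-$ has a $\Z$-basis $\mathbf B$, indexed by the simple nilpotent modules of the algebras $R(\beta)$, with the following properties.
\begin{enumerate}
\item The structure constants of multiplication and comultiplication are nonnegative integers.
\item For each dominant integral $\lambda$, the nonzero vectors $bv_\lambda$, $b\in\mathbf B$, form a basis of $L(\lambda)_\Z$. In this basis $e_i$ and $f_i$ have nonnegative integer matrices, and the dual basis is perfect.
\end{enumerate}
\end{THM}

We now describe the two ingredients of the proof. The first is the two-term resolution of $F_i$ found by Kang and Kashiwara. We compute the determinant of its differential, and this gives the character of $F_iM$ with no grading. Part (1) of Theorem \ref{THM-main} follows, and the Grothendieck group is an integrable highest weight module. For symmetrizable $A$ such a module is irreducible by the Casimir operator.

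The second ingredient replaces that last step. Every $A$ has a symmetrizable cover whose fibres are naturally ordered. An irreducible integrable module of the cover is completely reducible over $\g$, and its crystal becomes a crystal for $\g$. The model for this is the Fock space of Misra and Miwa \cite{MM}. Covers were applied to quiver Hecke algebras in a different way by Webster \cite{W2}. We bound the number of singular vectors by the number of highest elements of the crystal, by looking at their leading terms. Comparing characters then forces irreducibility.

Sections \ref{sec-perfect} and \ref{sec-KLR} contain background. We include the short proofs, because the usual references assume symmetrizability.

\medskip
\noindent{\bf Notation:}
\begin{itemize}
\item[-] Lie algebras are over $\Q$. The space $\h$ is a realization of $A$, with $\la h_i,\alpha_j\ra=a_{ij}$. We put $Q_+=\sum\Z_{\ge0}\alpha_i$ and $\lambda_i=\la h_i,\lambda\ra$.
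\item[-] $\hat\g=\hat\n^-\oplus\h\oplus\hat\n^+$ is the auxiliary algebra of \cite[\S1.2]{Kac}, so $\hat\n^-$ is free on the $f_i$. As in \cite{Kac}, $\g=\hat\g/\mathfrak r$, where $\mathfrak r$ is the largest ideal meeting $\h$ trivially.
\item[-] $e_i^{(m)},f_i^{(m)}$ are divided powers. The ring $U_\Z^-\subset U(\n^-)$ is generated by the $f_i^{(m)}$, and $L(\lambda)_\Z=U_\Z^-v_\lambda$.
\item[-] For a word $\nu=\nu_1\cdots\nu_n$ in $I$ we put $f_\nu=f_{\nu_n}\cdots f_{\nu_1}$. The word $\nu^{(a)}$ is $\nu$ with its $a$-th letter deleted.
\item[-] A $\hat\g$-module is {\it bounded} if it is a sum of finite dimensional weight spaces with weights in some $\lambda-Q_+$. A vector is {\it singular} if all the $e_i$ kill it.
\item[-] $\k$ is an algebraically closed field of any characteristic.
\end{itemize}

\section{Perfect bases and crystals}\label{sec-perfect}
\subsection{String parametrization}
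Let $V$ be a bounded module. Fix a sequence $i_1,i_2,\dots$ in which every index occurs infinitely often. For a finitely supported sequence $a$ of nonnegative integers put
$$\Theta_a=\cdots e_{i_2}^{(a_2)}e_{i_1}^{(a_1)}.$$
The {\it string} $\iota(v)$ of a nonzero weight vector $v$ is the lexicographically largest $a$ with $\Theta_av\ne0$. The vector $\operatorname{top}(v)=\Theta_{\iota(v)}v$ is singular. Thus $\iota(v)$ is the highest exponent of $\cdots\exp(t_2e_{i_2})\exp(t_1e_{i_1})v$. For reductive groups, this description of strings as highest terms is due to Kaveh \cite{Kav}. Put $\varepsilon_i(v)=\max\{m\mid e_i^mv\ne0\}$.

\begin{Def}[cf.\ \cite{BZ,BK}]
A weight basis $B$ of $V$ is {\it perfect} if, for all $i$ and $m$, the operator $e_i^{(m)}$ maps $\{b\in B\mid\varepsilon_i(b)=m\}$ injectively into $B$.
\end{Def}

For such a basis, $\ker e_i^m$ is spanned by the $b$ with $\varepsilon_i(b)<m$. An element $b$ is determined by $\iota(b)$ and $\operatorname{top}(b)\in B$. Hence the string of a linear combination is the largest string of a basis vector occurring in it.

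By a {\it crystal} we mean a set with a weight function, with values in some $\lambda-Q_+$, which for each $i$ is partitioned into {\it $i$-chains} $b_0,\dots,b_\ell$. Here $\wt b_m=\wt b_0-m\alpha_i$ and $\ell=\la h_i,\wt b_0\ra$. The operators $\tilde e_i,\tilde f_i$ move up and down the chains, and $\varepsilon_i(b_m)=m$. An element is {\it highest} if all $\varepsilon_i$ vanish on it.

A perfect basis of an integrable module is a crystal. Its $i$-chains are the fibres of $b\mapsto e_i^{(\varepsilon_i(b))}b$. Indeed, $e_i^{(m)}$ maps $V_{\mu-m\alpha_i}\cap\ker e_i^{m+1}$ onto $V_\mu\cap\ker e_i$ if $m\le\la h_i,\mu\ra$, and to zero otherwise.

\subsection{Reduction to rank two}
For symmetrizable matrices we use the following results of Kashiwara \cite{K1,K2}. The upper global basis of $L(\mu)$ at $q=1$ is perfect, with crystal $B(\mu)$. The restriction of $B(\mu)$ to a subdiagram is a disjoint union of such crystals, and so is a tensor product of them. Our convention is
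\begin{equation}\label{equ-tensor}
\varepsilon_i(b_1\otimes\cdots\otimes b_r)=\max_k\Big(\varepsilon_i(b_k)-\sum_{l<k}\la h_i,\wt b_l\ra\Big).
\end{equation}

If $J\subset I$ has at most two elements, the submatrix $A_J$ is symmetrizable. Call a crystal {\it locally standard} if, for every such $J$, each connected component for the indices in $J$ is one of Kashiwara's crystals $B_J(\mu)$.

\begin{Lem}[cf.\ {\cite[\S5]{BK}}]\label{lem-perfect}
The crystal of a perfect basis $B$ of a bounded integrable $\hat\g$-module $V$ is locally standard.
\end{Lem}
\begin{proof}
For $i\ne j$ the operator $(\operatorname{ad}f_i)^{1-a_{ij}}f_j$ commutes with $e_i$ and has negative $h_i$-weight. It therefore vanishes on $V$, which is a sum of finite dimensional $\mathfrak{sl}_2$-modules. The other Serre relations follow in the same way. By \cite[Theorems 9.11 and 10.7]{Kac}, $V$ is a direct sum of irreducible highest weight $\g(A_J)$-modules.

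The elements of $B$ killed by all $e_j$, $j\in J$, form a basis of the space of such vectors. Take them as generators of the summands, and let $B'$ be the union of the upper global bases. Use strings for a sequence in $J$. For each $a$, the space $\Theta_a\{v\mid v=0\text{ or }\iota(v)\le a\}$ has as a basis the tops of the elements of $B$ with string $a$. The same holds for $B'$. This gives a bijection $B\to B'$ preserving strings and tops, with a unitriangular transition matrix.

The determinant expansion of a triangular matrix has only one nonzero term. So the bijection does not depend on the sequence. Choosing $i_1=i$ shows that it preserves $i$-chains.
\end{proof}

The next lemma is of a familiar kind (\cite[\S2.4]{KMN}, \cite{St}).

\begin{Lem}\label{lem-rigid}
A connected locally standard crystal has a unique highest element. It is determined up to isomorphism by the weight of this element.
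\end{Lem}
\begin{proof}
Every sequence of raising operators terminates. If $\tilde e_ib$ and $\tilde e_jb$ are defined, both can be raised to the highest element of the $\{i,j\}$-component of $b$. The first claim follows by the diamond lemma.

Let $B,B'$ have the same highest weight. Suppose $\theta$ is a bijection between their elements of depth at most $n$ which preserves weights and the $\varepsilon_i$, and commutes with the $\tilde e_i$. Let $c$ have depth $n$, let $J=\{i,j\}$, and let $c_0$ be the highest element of the $J$-component of $c$. The $J$-components of $c_0$ and $\theta c_0$ are isomorphic, and the isomorphism agrees with $\theta$ in depth at most $n$.

Hence $\tilde f_ic$ is defined if and only if $\tilde f_i\theta c$ is, and the two have the same $\varepsilon_j$. Moreover $\tilde f_ic=\tilde f_jd$ if and only if $\tilde f_i\theta c=\tilde f_j\theta d$. So the rule $\tilde f_ic\mapsto\tilde f_i\theta c$ extends $\theta$ to depth $n+1$.
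\end{proof}

\section{Quiver Hecke algebras}\label{sec-KLR}
\subsection{Definitions}
Fix polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ over $\k$, with $Q_{ii}=0$ and, for $i\ne j$,
\begin{equation}\label{equ-Q}
Q_{ij}(u,v)\in t_{ij}u^{-a_{ij}}+\sum_{0\le p<-a_{ij},\ q>0}\k\,u^pv^q,\qquad t_{ij}\in\k^\times.
\end{equation}
For example, take $u^{-a_{ij}}+v^{-a_{ji}}$ if $a_{ij}<0$, and $1$ if $a_{ij}=0$. Put $t_{ii}=-1$.

Let $\beta\in Q_+$ have height $n$. The algebra $R(\beta)$ has three kinds of generators: orthogonal idempotents $e(\nu)$ with sum $1$, indexed by the words of weight $\beta$; {\it dots} $x_1,\dots,x_n$, which commute with each other and with the $e(\nu)$; and $\tau_1,\dots,\tau_{n-1}$. The remaining relations are
\begin{gather*}
\tau_ae(\nu)=e(s_a\nu)\tau_a,\qquad\tau_a\tau_b=\tau_b\tau_a\ \ (|a-b|>1),\qquad\tau_a^2e(\nu)=Q_{\nu_a\nu_{a+1}}(x_a,x_{a+1})e(\nu),\\
(\tau_ax_b-x_{s_a(b)}\tau_a)e(\nu)=\delta_{\nu_a,\nu_{a+1}}(\delta_{b,a+1}-\delta_{b,a})e(\nu),\\
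(\tau_{a+1}\tau_a\tau_{a+1}-\tau_a\tau_{a+1}\tau_a)e(\nu)=\delta_{\nu_a,\nu_{a+2}}\frac{Q_{\nu_a\nu_{a+1}}(x_a,x_{a+1})-Q_{\nu_a\nu_{a+1}}(x_{a+2},x_{a+1})}{x_a-x_{a+2}}e(\nu).
\end{gather*}
Choose a reduced word for each $w\in S_n$. The elements $\tau_wx_1^{p_1}\cdots x_n^{p_n}e(\nu)$ form a basis of $R(\beta)$. This is \cite[Theorem 3.7]{R}, which requires only $Q_{ii}=0$ and $Q_{ij}(u,v)=Q_{ji}(v,u)$. Consequently the module $M\circ N$ induced from $R(\beta)\otimes R(\gamma)$ to $R(\beta+\gamma)$ equals $\bigoplus_w\tau_w(M\otimes N)$, where $w$ runs over the shuffles.

Put $c=\sum_\nu x_1^{\lambda_{\nu_1}}e(\nu)$ and $R^\lambda(\beta)=R(\beta)/(c)$, with $R^\lambda(0)=\k$. Let $e(\beta,i)$ be the sum of the $e(\nu i)$ over the words $\nu$ of weight $\beta$. The functors
$$E_iN=e(\beta,i)N,\qquad F_iM=R^\lambda(\beta+\alpha_i)e(\beta,i)\otimes_{R^\lambda(\beta)}M$$
go between modules over $R^\lambda(\beta+\alpha_i)$ and $R^\lambda(\beta)$. The functor $F_i$ is left adjoint to $E_i$.

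We will use the standard intertwiners. Consider a finite dimensional module over an extension field of $\k$, and a joint generalized eigenspace of the dots in the image of $e(\nu)$. Suppose that one of the positions $a,a+1$ has letter $i$ and eigenvalue $z\ne0$, and the other has letter $j$ and eigenvalue $0$. On this space put
$$\sigma_a=\tau_a+\delta_{ij}(x_a-x_{a+1})^{-1}.$$
The relations show that $\sigma_a$ interchanges the two letters and the two eigenvalues. They also give
\begin{equation}\label{equ-sigma}
\sigma_a^2=Q_{\nu_a\nu_{a+1}}(x_a,x_{a+1})\quad(i\ne j),\qquad\sigma_a^2=-(x_a-x_{a+1})^{-2}\quad(i=j).
\end{equation}
In both cases the only eigenvalue of $\sigma_a^2$ is $t_{ij}z^{-a_{ij}}\ne0$.

Call a module {\it nilpotent} if it is finite dimensional and the dots act nilpotently. Every finite dimensional $R^\lambda(\beta)$-module is nilpotent. Otherwise the intertwiners would move the first nonzero entry of a joint eigenvalue to position $1$, although $x_1$ is nilpotent.

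\subsection{Simple modules}
The Verma module $\hat M(\lambda)$ of $\hat\g$ has the basis $f_\nu v_\lambda$. Let $\hat M(\lambda)^*$ be its contragredient, in which $e_i$ and $f_i$ act as the transposes of $f_i$ and $e_i$. Its singular vectors have weight $\lambda$, and they generate a copy of $L(\lambda)$. The character of a nilpotent module $M$ is the element
$$[M]\in\hat M(\lambda)^*,\qquad[M](f_\nu v_\lambda)=\dim e(\nu)M.$$
Clearly $[E_iM]=e_i[M]$.

The algebra $R(m\alpha_i)$ is the nil affine Hecke algebra. It has a unique simple nilpotent module $L(i^m)$, of dimension $m!$ (\cite[\S2.2]{KL1}). Hence $e_i^{(m)}$ sends characters to sums of characters.

\begin{Lem}[cf.\ \cite{GV}, {\cite[\S3.2]{KL1}}]\label{lem-simple}
Let $M$ be a simple nilpotent module and $m=\varepsilon_i([M])$. Then $e_i^{(m)}[M]=[N]$ for a simple module $N$, and $(N,m)$ determines $M$. Non-isomorphic simple nilpotent modules have distinct strings, and their characters are linearly independent.
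\end{Lem}
\begin{proof}
Choose a simple submodule $N\otimes L(i^m)$ of the $R(\beta-m\alpha_i)\otimes R(m\alpha_i)$-module $E_i^mM$. Then $E_iN=0$, and $M$ is a quotient of $N\circ L(i^m)$. No word of $N$ ends in $i$, so
$$E_i^m(N\circ L(i^m))=N\otimes L(i^m).$$
This simple module generates $N\circ L(i^m)$. Hence $E_i^m$ kills every proper submodule, and $M$ is the only simple quotient. This proves the first claim.

By iteration, $\iota([M])$ determines $M$. Also $\Theta_a[M]$ equals $[\k]$ for $a=\iota([M])$, and $0$ for larger $a$. This gives linear independence.
\end{proof}

Let $G(\lambda)\subset\hat M(\lambda)^*$ be the $\Q$-span of the characters of finite dimensional modules over the algebras $R^\lambda(\beta)$. By the lemma, it is their rational Grothendieck group, and the simple characters satisfy the condition defining a perfect basis.

\section{The induction functor}
\subsection{A determinant}
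Let $M$ be a finite dimensional $R^\lambda(\beta)$-module, with $\beta$ of height $n$. Put $Z=R(\alpha_i)=\k[z]$ and $M[z]=M\otimes Z$. Consider
$$X=Z\circ M=\bigoplus_{a=1}^{n+1}\tau_{a-1}\cdots\tau_1M[z],\qquad Y=M\circ Z=\bigoplus_{a=1}^{n+1}\tau_a\cdots\tau_nM[z].$$
These are free $\k[z]$-modules, and $z$ commutes with $R(\beta+\alpha_i)$. Write $X_{\le a}$ and $Y_{\ge a}$ for the partial sums. By the relations, these are stable under the dots and the idempotents. On the $a$-th subquotient $M[z]$, the dot $x_a$ acts as $z$, and the other dots act as those of $M$, in order.

Let $R'$ be the subalgebra generated by the idempotents, the dots and $\tau_2,\dots,\tau_n$. It commutes with $c$. For $n\ge1$ we have $Y_{\ge2}=R'M[z]$, so $cY_{\ge2}=0$. The relations also give $Y/Y_{\ge2}\cong Z\otimes M$ as a module over $R(\alpha_i)\otimes R(\beta)$. Multiplication by $c$ therefore defines a map $Z\otimes M\to Y$, and by adjunction a map
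$$P:X\to Y.$$
It is $\k[z]$-linear and natural in $M$. Its image is the submodule generated by $cY$, so its cokernel is $F_iM$. This is the map of \cite[\S4]{KK}.

\begin{Prop}\label{prop-det}
The map $P$ is injective, and
\begin{equation}\label{equ-char}
\dim e(\nu)F_iM=\sum_{a:\ \nu_a=i}\la h_i,\lambda-\alpha_{\nu_1}-\cdots-\alpha_{\nu_{a-1}}\ra\dim e(\nu^{(a)})M.
\end{equation}
Equivalently, $[F_iM]=f_i[M]$.
\end{Prop}
\begin{proof}
Extend scalars to $K=\k(z)$. The subquotients above have different joint eigenvalues, so the filtrations split uniquely under the dots. For $m\in M_K$, let $\xi_a(m)\in X_K$ and $\eta_a(m)\in Y_K$ be the lifts of $m$ from the $a$-th subquotients. They differ from $\tau_{a-1}\cdots\tau_1m$ and $\tau_a\cdots\tau_nm$ by elements of $(X_{\le a-1})_K$ and $(Y_{\ge a+1})_K$. So passing to these lifts does not change determinants.

The element $\tau_a$ preserves $X_{\le a-1}$ and $Y_{\ge a+2}$. Comparing eigenvalues and images in the subquotients, we get
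$$\sigma_a\xi_a(m)=\xi_{a+1}(m),\qquad\sigma_a\eta_{a+1}(m)=\eta_a(m),\qquad P\xi_1(m)=z^{\lambda_i}\eta_1(m).$$
By \eqref{equ-sigma}, $\sigma_b\eta_b(m)=\eta_{b+1}(T_bm)$. Here, on a word of $M$ whose $b$-th letter is $j$, the operator $T_b$ is $Q_{ij}(z,x_b)$ if $j\ne i$, and $-(z-x_b)^{-2}$ if $j=i$. Therefore
\begin{equation}\label{equ-P}
P\xi_a(m)=\eta_a(z^{\lambda_i}T_1\cdots T_{a-1}m).
\end{equation}
The $T_b$ commute, and $T_b$ has the single eigenvalue $t_{ij}z^{-a_{ij}}$. So the determinant of $P:e(\nu)X\to e(\nu)Y$ is a nonzero constant times $z^d$, where $d$ is the right side of \eqref{equ-char}. A square matrix over $\k[z]$ with this determinant is injective, and its cokernel has dimension $d$. Finally, the coefficients in \eqref{equ-char} are those of the vectors $f_{\nu^{(a)}}v_\lambda$ in $e_if_\nu v_\lambda$.
\end{proof}

\begin{Cor}\label{cor-int}
The algebras $R^\lambda(\beta)$ are finite dimensional, and $E_i,F_i$ are exact and preserve projectives. The space $G(\lambda)$ is an integrable submodule of $\hat M(\lambda)^*$ containing $L(\lambda)$. The crystal $C(\lambda)$ of its basis of simple characters is connected and locally standard.
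\end{Cor}
\begin{proof}
Finite dimensionality follows by induction from $R^\lambda(\beta+\alpha_i)e(\beta,i)=F_iR^\lambda(\beta)$. The modules $X$ and $Y$ depend exactly on $M$, and $P$ is injective. So $F_i$ is exact by the snake lemma.

Hence $R^\lambda(\beta+\alpha_i)e(\beta,i)$ is a projective right $R^\lambda(\beta)$-module. Applying the anti-involution $\psi$ that fixes the generators, we see that $E_i$ preserves projectives. So does $F_i$, because its right adjoint is exact.

Proposition \ref{prop-det} shows that $G(\lambda)$ is a submodule. Let $N$ be simple with $E_iN=0$, and let $\ell$ be the $h_i$-weight of $[N]$. Then $[E_iF_iN]=\ell[N]$, so $\ell\ge0$. The $\mathfrak{sl}_2$ relations give $[E_i^{\ell+1}F_i^{\ell+1}N]=0$. By adjunction $F_i^{\ell+1}N=0$. Every simple module is a quotient of some $F_i^mN$ with such an $N$, so $f_i$ is locally nilpotent.

Lemma \ref{lem-perfect} now applies. The crystal is connected because $[\k]$ is its only highest element.
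\end{proof}

\subsection{Commutation relations}
Consider the natural maps of \cite[\S4.1]{R} and \cite[\S5]{KK}:
\begin{align*}
s&:F_iE_jM\to E_jF_iM,&r\otimes m&\mapsto r\tau_n\otimes m,\\
u_k&:M\to E_iF_iM,&m&\mapsto x_{n+1}^k\otimes m,\\
c_k&:F_iE_iM\to M,&r\otimes m&\mapsto rx_n^km.
\end{align*}

\begin{Prop}\label{prop-comm}
For $i\ne j$ the map $s$ is an isomorphism. For $i=j$ put $\ell=\la h_i,\lambda-\beta\ra$. Then $(s,u_0,\dots,u_{\ell-1})$ is an isomorphism if $\ell\ge0$, and $(s,c_0,\dots,c_{-\ell-1})$ is an isomorphism if $\ell<0$.
\end{Prop}
\begin{proof}
By Proposition \ref{prop-det}, the source and target have equal dimensions in each case. So it is enough to prove surjectivity.

Let $Y'\subset E_jY$ be spanned by the $r\tau_n(m\otimes1)$, where $m\in E_jM$ and $r$ involves only the first $n$ positions. Its image in $E_jF_iM$ is the image of $s$. Moving powers of $x_{n+1}$ across $\tau_n$ gives $E_jY=Y'$ for $i\ne j$, which settles that case. It also gives $E_iY=Y'+M[z]$.

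Now let $i=j$. Let $\pi:E_iY_K\to M_K$ be the projection onto the generalized eigenspace where $x_{n+1}$ has eigenvalue $z$. It is $R(\beta)$-linear and is the identity on $M[z]$. The definition of $\sigma_n$ gives
\begin{equation}\label{equ-pi}
\pi(r\tau_n(m\otimes1))=r(z-x_n)^{-1}m=\sum_{k\ge0}c_k(r\otimes m)z^{-k-1}.
\end{equation}
Hence $y-[\pi y]_+\in Y'$ for all $y\in E_iY$, where $[\ ]_+$ denotes the polynomial part.

For $p\in M[z]$ put $y_p=P(\tau_n\cdots\tau_1p)$. This element vanishes in $E_iF_iM$. By \eqref{equ-P}, $\pi y_p=\vartheta p$ with $\vartheta=z^{\lambda_i}T_1\cdots T_n$. By \eqref{equ-Q}, on each $e(\nu)M$ the operator $\vartheta$ is a nonzero scalar times $z^\ell$, plus lower powers of $z$.

Thus every $[\vartheta p]_+$ maps into the image of $s$. If $\ell\ge0$, these polynomials and those of degree less than $\ell$ span $M[z]$, and we are done.

If $\ell<0$, the $[\vartheta p]_+$ already span $M[z]$, so $s$ is onto. For $\deg p<-\ell$ we have $y_p\in Y'$. Write $y_p=\sum r\tau_n(m\otimes1)$. Then $\sum r\otimes m$ lies in $\ker s$. By \eqref{equ-pi}, its images under $c_0,\dots,c_{-\ell-1}$ are the coefficients of $z^{-1},\dots,z^\ell$ in $\vartheta p$. These can be prescribed arbitrarily by the choice of $p$.
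\end{proof}

This proves Theorem \ref{THM-main}(1).

\section{Main result}\label{sec-main}
\begin{Th}\label{th-main}
For every dominant integral weight $\lambda$ we have $G(\lambda)=L(\lambda)$. The contravariant form on this module is positive definite.
\end{Th}

We first deduce the statements in the introduction.

\begin{proof}[Proof of Theorem \ref{THM-main}(2) and Corollary \ref{COR-dim}]
Let $K(\lambda)$ be the Grothendieck group of projectives. The pairing $\la N,M\ra=\dim\Hom(N,M)$ identifies it with the dual of the lattice spanned by the simple characters. Adjunction gives $\la F_iN,M\ra=\la N,E_iM\ra$.

A module and its $\psi$-twisted dual have the same character. So $\la N,M\ra=\dim N^\psi\otimes_{R^\lambda(\beta)}M$, where $N^\psi$ is $N$ viewed as a right module through $\psi$. This gives $\la E_iN,M\ra=\la N,F_iM\ra$. Hence $K(\lambda)\otimes\Q$ is the contragredient of $G(\lambda)$, which is $L(\lambda)$.

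The elements of $L(\lambda)_\Z$ pair integrally with characters. By Lemma \ref{lem-simple}, the vectors $f_{i_1}^{(a_1)}f_{i_2}^{(a_2)}\cdots v_\lambda$, where $a$ runs over the strings of simple modules, pair unitriangularly with the simple characters. So $K(\lambda)=L(\lambda)_\Z$.

The form $\dim\Hom$ on $K(\lambda)$ satisfies $(v_\lambda,v_\lambda)=1$ and $(f_ix,y)=(x,e_iy)$. It is therefore the contravariant form. The corollary follows, since $R^\lambda(\beta)e(\nu)$ has class $f_\nu v_\lambda$.
\end{proof}

The proof of Theorem \ref{th-main} occupies the rest of the section.

\subsection{An ordered symmetrizable cover}
Put $\tilde I=\Q_{>0}\times I$. For $u=(d,i)$ and $v=(d',j)$ define
$$\tilde a_{uv}=\begin{cases}a_{ij}&\text{if }d\,a_{ij}=d'a_{ji},\\0&\text{otherwise.}\end{cases}$$
This is a generalized Cartan matrix, symmetrized by the numbers $d$. There are no edges inside a fibre $\tilde I_i=\Q_{>0}\times\{i\}$. If $a_{ij}<0$, the edges between $\tilde I_i$ and $\tilde I_j$ form an {\it order preserving} bijection. Order $\tilde I$ first by $d$ and then by a fixed order on $I$.

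Let $\tilde\lambda$ take the value $\lambda_i$ on $h_{(1,i)}$, and $0$ on the other simple coroots. Let $V$ be the irreducible module of the cover with highest weight $\tilde\lambda$. It is the union of the corresponding modules for the finite subdiagrams. Its weights are written $\gamma=\tilde\lambda-\sum\beta_u\alpha_u$.

The diagram is locally finite. If $u$ lies outside the supports of $\tilde\lambda$ and $(\beta_v)$ and is not adjacent to the latter, then $e_u,f_u,h_u$ kill $V_\gamma$. So the vectors of bounded depth span a finite dimensional space and involve only a finite subdiagram. In particular $V$ has a perfect basis with crystal $\tilde B=B(\tilde\lambda)$. It also has a positive definite contravariant form (\cite[Theorem 11.7]{Kac}).

Define operators on $V$ by
$$e_i=\sum_{u\in\tilde I_i}e_u,\qquad f_i=\sum_{u\in\tilde I_i}f_u,$$
and let $\h$ act on $V_\gamma$ by the weight $\lambda-\sum\beta_{(d,i)}\alpha_i$. For $v\in\tilde I_j$ we have $\sum_{u\in\tilde I_i}\tilde a_{uv}=a_{ij}$. It follows that $V$ is a bounded $\hat\g$-module. The form is still contravariant, so taking orthogonal complements gives
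\begin{equation}\label{equ-V}
V=\bigoplus_\mu L(\mu)^{\oplus m_\mu},
\end{equation}
where $m_\mu$ is the dimension of the space of singular vectors of weight $\mu$. Since $m_\lambda=1$, the form on $L(\lambda)$ is positive definite.

Next we make $\tilde B$ a crystal for $A$. Under the indices in $\tilde I_i$, a component of $\tilde B$ is a product of chains, one for each $u\in\tilde I_i$, almost all of them trivial. Regard it as their tensor product, taken in increasing order of $u$. This defines the $i$-chains. By \eqref{equ-tensor}, an element $b\in\tilde B_\gamma$ is highest for $A$ if and only if
\begin{equation}\label{equ-highest}
\varepsilon_u(b)\le\kappa_u(\gamma)\quad\text{for all }u,\qquad\text{where}\quad\kappa_{(d,i)}(\gamma)=\sum_{d'<d}\la h_{(d',i)},\gamma\ra.
\end{equation}
Let $n_\mu$ be the number of these elements of $\h$-weight $\mu$.

\begin{Lem}\label{lem-cover}
As a crystal for $A$, $\tilde B$ is the disjoint union over $\mu$ of $n_\mu$ copies of $C(\mu)$.
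\end{Lem}
\begin{proof}
Let $J=\{i,j\}$. The diagram $\tilde I_i\cup\tilde I_j$ is a disjoint union of copies of $J$. If $a_{ij}=0$, we form the copies by pairing $(d,i)$ with $(d,j)$. The two fibres order these copies in the same way.

A component of $\tilde B$ for this subdiagram is a product of crystals $B_J(\mu_k)$, almost all trivial. Our $i$-chains and $j$-chains are both those of their ordered tensor product. Hence $\tilde B$ is locally standard. Now apply Lemma \ref{lem-rigid} and Corollary \ref{cor-int}.
\end{proof}

\subsection{Leading terms of singular vectors}
Write a nonzero $x\in V$ as a sum of weight vectors $x_\gamma$ for the cover. Its {\it leading term} is the nonzero $x_\gamma$ for which $(\beta_u)_{u\in\tilde I}$ is lexicographically smallest.

\begin{Lem}\label{lem-leading}
We have $m_\mu\le n_\mu$ for all $\mu$.
\end{Lem}
\begin{proof}
First let $W=W_1\otimes\cdots\otimes W_r$ be a tensor product of irreducible $\mathfrak{sl}_2$-modules, with highest vectors $w_k$ of weights $\ell_k$. We claim that the lexicographically smallest monomial $f^{p_1}w_1\otimes\cdots\otimes f^{p_r}w_r$ in a nonzero singular vector satisfies
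\begin{equation}\label{equ-lattice}
p_k\le\sum_{l<k}(\ell_l-2p_l)\quad\text{for all }k.
\end{equation}
To see this, construct a basis of singular vectors by the Clebsch-Gordan rule, one factor at a time. A singular vector $y$ of weight $\ell$ in the first $k-1$ factors gives the singular vectors
$$y\otimes f^pw_k+\sum_{a>0}\rho_a\,f^ay\otimes f^{p-a}w_k,\qquad0\le p\le\min(\ell,\ell_k),$$
for suitable scalars $\rho_a$. The smallest monomial of such a vector is that of $y$, tensored with $f^pw_k$. So the smallest monomials of the basis vectors are distinct and satisfy \eqref{equ-lattice}. This proves the claim.

Now let $x\in V$ be singular for $\hat\g$, with leading term $x_\gamma$. Fix $i$. Decompose $V$ into irreducible modules $W$ for the commuting copies of $\mathfrak{sl}_2$ indexed by $\tilde I_i$, each spanned by weight vectors of the cover. The projection of $x$ to each $W$ is killed by $e_i$. Its component of weight $\gamma$, if nonzero, is its smallest monomial. So \eqref{equ-lattice} gives
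$$\kappa_u(\gamma)\ge0\quad\text{and}\quad e_u^{\kappa_u(\gamma)+1}x_\gamma=0\qquad\text{for all }u\in\tilde I.$$

Since $V$ has a perfect basis for the cover, these equations define a subspace of $V_\gamma$ whose dimension is the number of $b\in\tilde B_\gamma$ satisfying \eqref{equ-highest}. Filter the singular vectors of $\h$-weight $\mu$ by their leading weights. Each subquotient embeds in one of these subspaces, and summing over $\gamma$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Compare formal $\h$-characters coefficient by coefficient. We use \eqref{equ-V}, then Lemma \ref{lem-leading} together with $L(\mu)\subset G(\mu)$, and then Lemma \ref{lem-cover}:
$$\ch V=\sum_\mu m_\mu\ch L(\mu)\le\sum_\mu n_\mu\ch G(\mu)=\sum_{b\in\tilde B}e^{\wt b}=\ch V.$$
All coefficients are finite, so equality holds for each $\mu$. Since $m_\lambda=n_\lambda=1$, we get $G(\lambda)=L(\lambda)$. Positivity was noted after \eqref{equ-V}.
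\end{proof}

\section{An example}
Let
$$A=\begin{pmatrix}2&-2&-1\\-1&2&-1\\-1&-1&2\end{pmatrix},\qquad Q_{12}=u^2+v,\qquad Q_{13}=Q_{23}=u+v.$$
This matrix is not symmetrizable, and the $Q_{ij}$ are homogeneous only if all dots have degree $0$. Take $(\lambda_1,\lambda_2,\lambda_3)=(0,1,0)$ and $\beta=\alpha_1+\alpha_2+\alpha_3$. Only the words $213$ and $231$ survive in $R^\lambda(\beta)$. Formula \eqref{equ-char} gives the following values of $\dim e(\nu)R^\lambda(\beta)e(\nu')$:
$$\begin{array}{c|cc}&213&231\\\hline213&4&2\\231&2&3\end{array}$$
Each word supports a one dimensional module, and $\dim L(\lambda)_{\lambda-\beta}=2$. So these are all the simple modules of this $11$-dimensional algebra, and the table is its Cartan matrix.

The relevant component of the cover is the infinite chain
$$\cdots-(\tfrac12,3)-(\tfrac12,1)=(1,2)-(1,3)-(1,1)=(2,2)-\cdots.$$
The space $V_{\lambda-\beta}$ has one basis vector for each interval of three vertices containing $(1,2)$, so it has dimension $3$. Only the rightmost interval satisfies \eqref{equ-highest}. It is the leading term of the singular vector orthogonal to $L(\lambda)_{\lambda-\beta}$.

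\section{Positive bases}
\begin{proof}[Proof of Theorem \ref{THM-basis}]
Identify every $\hat M(\lambda)^*$ with the graded dual of $U(\hat\n^-)$. Let $G$ be the span of the characters of all nilpotent modules. Every such module factors through some $R^\lambda(\beta)$, so $G=\bigcup_\lambda G(\lambda)$. By Theorem \ref{th-main},
$$G^\perp=\{u\in U(\hat\n^-)\mid uv_\lambda=0\text{ in }L(\lambda)\text{ for all dominant integral }\lambda\}.$$

On characters, induction is the shuffle product, which is dual to comultiplication. Restriction is deconcatenation, which is dual to multiplication with the factors reversed. Hence $G^\perp$ is both an ideal and a coideal. By the Milnor-Moore theorem,
$$U(\hat\n^-)/G^\perp=U(\hat\n^-/\mathfrak a),\qquad\mathfrak a=G^\perp\cap\hat\n^-.$$

Since $G^\perp$ is two-sided, $\mathfrak a$ consists of the elements of $\hat\n^-$ that annihilate every $L(\lambda)$. The annihilator of these modules in $\hat\g$ is an ideal containing $\mathfrak r$. It meets $\h$ trivially, because the dominant integral weights span $\h^*$. So it equals $\mathfrak r$, and $G$ is the graded dual of $U(\n^-)$.

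Let $\mathbf B$ be dual to the basis of simple characters. Divided power monomials pair integrally with characters, and those indexed by strings pair unitriangularly with the simple ones. Hence $\mathbf B$ is a $\Z$-basis of $U_\Z^-$. Its structure constants are composition multiplicities of restricted and induced simple modules. This proves (1).

The map $u\mapsto uv_\lambda$ is dual to the inclusion $G(\lambda)\subset G$, and $G(\lambda)$ is spanned by a subset of the simple characters. So the nonzero $bv_\lambda$ form the basis dual to the perfect basis of $G(\lambda)$. They are the classes of the indecomposable projective modules. Since $E_i$ and $F_i$ preserve projectives, (2) follows.
\end{proof}

\end{document}
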